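\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\D}{\mathcal D}
\newcommand{\Crit}{\mathcal C}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Sine}{\mathrm{Sine}_\beta}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Universality for polynomials in invariant ensembles]
{Universality in the bulk for polynomials in orthogonal, unitary and symplectic ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}

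\begin{abstract}
We prove bulk universality for the eigenvalues of a noncommutative polynomial $P(X_1,\dots,X_d)$ in random matrices of orthogonal ($\beta=1$), unitary ($\beta=2$) or symplectic ($\beta=4$) type. The matrices may be self-adjoint or group valued. They interact through an arbitrary polynomial potential, and we assume only that their norms stay bounded. The polynomial $P$ is arbitrary, except that $P-E$ should not factor for typical $E$. The local statistics are shown to be those of the Gaussian ensembles outside a set of energies of vanishing measure; see Theorem~\ref{main}.

The proof uses no formula for the eigenvalue density, no local law and no comparison with a Gaussian matrix. We show that, apart from finitely many atoms, every large $N$ limit of $P(X)$ has an absolutely continuous distribution and generates a maximal abelian subalgebra. This macroscopic ergodicity is enough to produce the microscopic loop equations, which determine the limit by a theorem of Bourgade and Huang.
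\end{abstract}
\maketitle

\section{Introduction}

The ensembles studied here consist of $d$-tuples $X=(X_1,\dots,X_d)$ of $N\times N$ real, complex or quaternionic matrices ($\beta=1,2,4$) with distribution
\begin{equation}\label{law}
\frac1{Z_N}\exp\Big(-\frac{\beta N^2}{2}\av{V_N(X)}\Big)\,dX .
\end{equation}
The first $d_0$ matrices, $0\le d_0\le d$, are self-adjoint. The others belong to $O(N)$, $U(N)$ or $Sp(N)$, and $dX$ is the product of Lebesgue and Haar measures. A quaternionic matrix is regarded as a complex matrix of size $2N$, and $\av{\cdot}$ is the trace divided by $N$ (by $2N$ if $\beta=4$), also for block matrices.

The potential $V_N$ is a self-adjoint element of the $*$-algebra
$$\A=\C\langle x_1,\dots,x_{d_0},x_{d_0+1}^{\pm1},\dots,x_d^{\pm1}\rangle ,$$
freely generated by $d_0$ self-adjoint and $d-d_0$ unitary elements. It stays in a fixed finite-dimensional subspace and converges to some $V$. For $\beta=1,4$ its coefficients are real. Our only further assumption on the ensemble is that, for some $R\ge1$,
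\begin{equation}\label{norm}
\Prob\{\|X\|\le R\}\to1,\qquad \|X\|\equiv\max_j\|X_j\|.
\end{equation}
This is automatic for $d_0=0$, which covers Haar matrices and gauge theories on a finite lattice at any coupling. It is classical for independent matrices with weights $e^{-\operatorname{tr}(\kappa_{2m}M^{2m}+\cdots)}$, which take the form \eqref{law} after $M=N^{1/(2m)}X_j$. It also holds for a large class of nonconvex interacting potentials; see \cite{GM} and the Appendix.

Let $P\in M_r(\A)$ be self-adjoint, with real coefficients if $\beta=1,4$. The case to keep in mind is $r=1$. Denote by $\lambda_1\le\dots\le\lambda_{rN}$ the eigenvalues of $H=P(X)$, each Kramers pair being counted once if $\beta=4$, and set
$$\mu_N=\frac1N\sum_i\delta_{\lambda_i},\qquad \Xi_{N,E}=\sum_i\delta_{N(\lambda_i-E)} .$$
The Universality Conjecture predicts that in the bulk $\Xi_{N,E}$ forgets both $V$ and $P$. It should approach the process $\Sine$, the bulk limit of the Gaussian ensemble with the same $\beta$.

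For a single self-adjoint matrix and $P=x_1$ this is well understood. The case $\beta=2$ is treated in \cite{PS,DKMVZ}. Deift and Gioev \cite{DG} proved it for $\beta=1,4$ and all the polynomial weights above, and more general potentials and all $\beta$ were reached in \cite{Sh,BEY,BFG}. These works all start from the explicit joint density of the eigenvalues.

For several matrices there is in general no such density, and much less is known. Certain complex two-matrix models are determinantal \cite{DK}. Che and Landon \cite{CL} treated the sum of two independently rotated matrices. Figalli and Guionnet \cite{FG} treated, for $\beta=1,2$, weakly interacting matrices in convex potentials and polynomials close to $x_1$. Very recently Guionnet, Huang and Wang \cite{GHW}, building on the local law of \cite{EKN}, proved universality for every noncomposite polynomial in independent real or complex \emph{Wigner} matrices. Their proof rests on a finite-dimensional Dyson equation, which reflects the independence of the entries. For the ensembles \eqref{law} the corresponding equations do not close, and in general it is not even known whether $\mu_N$ converges.

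Some condition on $P$ is needed: the eigenvalues of $X_1^2$ near $E>0$ come in two families which do not repel each other. We call $P$ \emph{irreducible} if, for almost every $E\in\R$, every factorization $P-E=f_1f_2$ in $M_r(\A)$ has an invertible factor. If $r=1$ and $d_0=d$, then by Vol\v{c}i\v{c}'s free Bertini theorem \cite{Vl} a nonconstant $P$ is irreducible exactly when it is \emph{noncomposite}. This means that it is not of the form $\varphi(q)$ with $q\in\A$, $\varphi\in\C[t]$, $\deg\varphi\ge2$, and it is the condition used in \cite{GHW}.

A \emph{configuration} is a locally finite sum of unit point masses on $\R$; configurations carry the vague topology. For a function $F$ of a configuration, let $F_\beta(\varrho)$ be its expectation under $\Sine$ with intensity $\varrho$, and $F_\beta(0)=F(\emptyset)$.

\begin{theorem}\label{main}
Let $\beta=1$, $2$ or $4$, assume \eqref{norm}, and let $P$ be irreducible. Let $N\to\infty$ along any sequence for which $\mu_N$ converges in law to a (possibly random) measure $\mu$. Then almost surely $\mu$ is the sum of an absolutely continuous measure $\rho(E)\,dE$ and a measure on a finite set $\Crit$ that depends only on $P$. For every bounded interval $I$ and every bounded continuous real $F$,
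\begin{equation}\label{main1}
\Big(\mu_N,\ \int_I F(\Xi_{N,E})\,dE\Big)\longrightarrow\Big(\mu,\ \int_I F_\beta(\rho(E))\,dE\Big)\qquad\text{in law}.
\end{equation}
If $\mu$ is not random, then moreover
\begin{equation}\label{main2}
\int_I\big|\,\E F(\Xi_{N,E})-F_\beta(\rho(E))\,\big|\,dE\longrightarrow0 .
\end{equation}
\end{theorem}

\begin{remark}
By \eqref{norm}, every sequence of $N$'s has a subsequence to which the theorem applies, so no knowledge of the phases of the model is required. For independent matrices as in the examples above, the whole sequence converges and $\mu$ is not random, by asymptotic freeness \cite{Vo}. If $r=1$, $d_0=d$ and $P$ is nonconstant, then $\mu$ has no atoms (Remark~\ref{free}), and the theorem accounts for all but $o(N)$ of the eigenvalues.
\end{remark}

For $\Sine$ with intensity one, let $\mathcal E_\beta(t)$ be the probability that an interval of length $t$ is empty, and let $p_\beta$ be the Gaudin--Mehta spacing distribution.

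\begin{corollary}\label{cor}
In Theorem~\ref{main} let $\mu$ be nonrandom. Then for $t>0$
$$\int_I\big|\Prob\{\text{no eigenvalues in }(E,E+t/N)\}-\mathcal E_\beta(t\rho(E))\big|\,dE\to0 .$$
If $\mu$ has no atom in the closure of $I$, then for $\varphi\in C_c([0,\infty))$, in probability,
$$\frac1N\sum_{\lambda_i\in I}\varphi\big(N(\lambda_{i+1}-\lambda_i)\big)\to\int_I\rho(E)\int\varphi\Big(\frac{t}{\rho(E)}\Big)\,p_\beta(dt)\,dE .$$
\end{corollary}

\begin{remark}
Since the absolute value in \eqref{main2} is inside the integral, \eqref{main2} is universality at a fixed energy outside an $N$-dependent set of vanishing measure. We do not show that this set is empty, we obtain no rate, and we prove convergence of point processes rather than of correlation functions. In the special cases of one matrix, and of independent Gaussian matrices with $\beta=1,2$, the works quoted above are therefore more precise. Spectral edges and reducible $P$ are not considered.
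\end{remark}

We now state the result of Bourgade and Huang which identifies the limit. A \emph{Nevanlinna function} is a holomorphic function $s$ on $\C\setminus\R$ with $s(\bar\zeta)=\overline{s(\zeta)}$ and $\im s\ge0$ in the upper half plane. Put
$$\kappa=\frac2\beta-1,\qquad T_s(\zeta,\zeta')=\frac{\partial}{\partial\zeta'}\,\frac{s(\zeta)-s(\zeta')}{\zeta-\zeta'} .$$
Let $s$ be a random Nevanlinna function whose representing measure $\Xi$ is a configuration and whose values have all moments. Suppose that for all $n\ge1$ and all nonreal $\zeta_1,\dots,\zeta_n$
\begin{equation}\label{BH}
\E\Big[\big(s(\zeta_1)^2+1+\kappa s'(\zeta_1)\big)\prod_{i=2}^n s(\zeta_i)
+\frac2\beta\sum_{i=2}^nT_s(\zeta_1,\zeta_i)\prod_{l\ne1,i}s(\zeta_l)\Big]=0 .
\end{equation}
Then, for rational $\beta$, $\Xi$ is $\Sine$ with intensity $1/\pi$ \cite[Theorems 1.5 and 1.9]{BH}.

The plan of deducing \eqref{BH} from an ergodic property of the eigenvectors is that of \cite{BH,GHW}, where the property comes from local laws. Our argument differs in two respects. First, by the weak type inequality for the Hilbert transform, it suffices to have ergodicity \emph{after} the limit $N\to\infty$, as in the Shnirelman type theorems of \cite{Z}. Random energies were used in \cite{AW} to obtain limiting Nevanlinna functions, and they serve the same purpose here. Second, this ergodicity follows from the Schwinger--Dyson equations alone, for every potential, without solving them.

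Section~\ref{aux} states the auxiliary results, and Section~\ref{proofmain} derives Theorem~\ref{main} and Corollary~\ref{cor} from them. The two results which concern finite matrices are proved in Section~\ref{finite}, absolute continuity in Section~\ref{secac}, and ergodicity in Section~\ref{secerg}. The Appendix checks the hypotheses in examples.

\medskip
\noindent\textbf{Notational remark:} Constants $c,C$ do not depend on $N$. Inside $\av{\cdot}$ we write $q$ for $q(X)$. Rows and columns have $r$ entries. Convergence ``in measure'' refers to Lebesgue measure in $E$.

\section{Auxiliary results}\label{aux}

Let $\partial_j:\A\to\A\otimes\A$ be the derivation with $\partial_jx_k=0$ for $k\ne j$ and
$$\partial_jx_j=1\otimes1\quad(j\le d_0),\qquad \partial_jx_j=i\,1\otimes x_j\quad(j>d_0).$$
We write $\partial_jq=\sum q'\otimes q''$. Let $D_j^g$ denote the derivative along the flow $X_j\mapsto X_j+tg$, respectively $X_j\mapsto e^{itg}X_j$. Then $D_j^gq=\sum q'gq''$. We use the same notation for matrices over $\A$; if $q\in M_r(\A)$, then the $q'$ are columns and the $q''$ are rows. In particular, as $P=P^*$,
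\begin{equation}\label{dP}
\partial_jP=\sum_{k\in\Lambda_j}a_k\otimes b_k=\sum_{k\in\Lambda_j}b_k^*\otimes a_k^* ,
\end{equation}
where the entries of $a_k,b_k$ are multiples of subwords of the words in $P$. The symbol $\sum_{k\sim l}$ stands for $\sum_j\sum_{k,l\in\Lambda_j}$. For linear functionals $\psi,\tilde\psi$ on $M_r(\A)$ set
$$\Gamma(\psi,\tilde\psi)=\sum_{k\sim l}\psi(a_kb_l)\,\tilde\psi(a_lb_k).$$
When $\psi,\tilde\psi$ are the states of two eigenvectors of $H$, this number measures the repulsion between their eigenvalues.

We call a tracial state $\tau$ on $\A$ \emph{regular} if the $x_j$ are bounded in its GNS representation and there are $\xi_j\in L^2(\tau)$ satisfying the Schwinger--Dyson equations
\begin{equation}\label{SD}
\tau(\xi_jq)=(\tau\otimes\tau)(\partial_jq),\qquad q\in\A,\quad 1\le j\le d.
\end{equation}
Given $\tau$ and the $\xi_j$, define
\begin{equation}\label{K}
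K=\sum_j\sum_{l\in\Lambda_j}\Big(a_l\xi_jb_l-\sum\tau(b_l')\,a_lb_l''-\sum\tau(a_l'')\,a_l'b_l\Big).
\end{equation}

For finite $N$ put
$$\tau_N(q)=\av{q},\qquad G_N(z)=(H-z)^{-1},\qquad m_N(q;z)=\av{qG_N(z)} .$$
Let $K_N$ be \eqref{K} with $\tau_N$ in place of $\tau$ and with $\xi_j=\sum V_N''V_N'$.

For $\beta=1,4$ let $\dagger$ denote the transpose, respectively the quaternion dual. It corresponds to the linear anti-automorphism of $\A$ with $x_j^\dagger=x_j^*$, combined with transposition for matrices over $\A$. Thus $P^\dagger=P$ and $V_N^\dagger=V_N$. Set $\epsilon_j=1$ for $j\le d_0$ and $\epsilon_j=-1$ otherwise. The admissible directions $g$ in $D_j^g$ form the space $\mathfrak h_j$ of Hermitian matrices with $g^\dagger=\epsilon_jg$ (all Hermitian matrices if $\beta=2$). We extend $D_j^g$ complex linearly in $g$. Terms containing $\dagger$ always carry the factor $\kappa$, and so are absent for $\beta=2$.

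\begin{theorem}\label{loop}
(i) Let $G=G_N(z)$, $Y_j=\sum_{l\in\Lambda_j}b_lGa_l$ and $\D=\frac2{\beta N^2}\sum_jD_j^{Y_j}$. For every Lipschitz function $\Phi(X)$ supported in $\{\|X\|\le R+1\}$ we have $\E[\Phi\,\mathcal L_N]=\E[\D\Phi]$, where
$$
\begin{aligned}
\mathcal L_N={}&\sum_{k\sim l}m_N(a_kb_l;z)\,m_N(a_lb_k;z)+m_N(K_N;z)\\
&+\frac\kappa N\sum_{k\sim l}\epsilon_j\av{G\,b_l^\dagger b_k\,G\,a_la_k^\dagger}+O\big(N^{-1}\av{|G|}\big).
\end{aligned}
$$
(ii) Under \eqref{norm}, every subsequential limit in law of $\tau_N$ is almost surely regular, with $\xi_j=\sum V''V'$.
\end{theorem}

Now fix a regular $\tau$. Let $\M$ be the von Neumann algebra generated by $M_r(\A)$. Extend $\tau$ to $\M$ by summing over the diagonal, so that the identity of $\M$ has trace $r$. Let $h\in\M$ be the image of $P$ and $G(z)=(h-z)^{-1}$. For $y\in L^1(\M)$ define $\mu$, $\phi_E(y)$ and $m(y;z)$ by
$$\mu(\Delta)=\tau(1_\Delta(h)),\qquad \tau(y1_\Delta(h))=\int_\Delta\phi_E(y)\,\mu(dE),\qquad m(y;z)=\tau(yG(z)).$$
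The map $y\mapsto\phi_\cdot(y)$ is the conditional expectation onto the functions of $h$. Since $M_r(\A)$ has countable dimension, we may take $\phi_E$ to be a state on it for $\mu$-almost every $E$.

Let $\rho$ be the density of the absolutely continuous part of $\mu$, and let $S=\{\rho>0\}$. By Fatou's theorem the limits $m_\pm(y)=m(y;E\pm i0)$ exist for almost every $E$, and
\begin{equation}\label{jump}
m_+(y)-m_-(y)=2\pi i\rho(E)\phi_E(y)\qquad\text{a.e. on }S .
\end{equation}
We abbreviate $m_\pm=m_\pm(1)$.

\begin{theorem}\label{ac}
For every self-adjoint $P$ there is a finite set $\Crit\subset\R$ with the following property. For every regular $\tau$, the measure $\mu$ is absolutely continuous on $\R\setminus\Crit$, and $\Gamma(\phi_E,\phi_E)>0$ for almost every $E\in S$. Also
\begin{equation}\label{macro}
\sum_{k\sim l}m(a_kb_l;z)\,m(a_lb_k;z)+m(K;z)=0,\qquad z\notin\R .
\end{equation}
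\end{theorem}

The next statement is our main technical result. Put $\omega(t)=\prod_{e\in\Crit}(t-e)$.

\begin{theorem}\label{erg}
Let $\tau$ be regular and $P$ irreducible. If $y\in\M$ commutes with $h$, then $\omega(h)y$ is a function of $h$. Consequently, for every $q\in M_r(\A)$ and $\delta>0$ there are $\varphi\in\C[t]$ and $q_1,q_2\in M_r(\A)$ such that
\begin{equation}\label{dec}
\omega(P)\,q=\varphi(P)+[P,q_1]+q_2,\qquad \tau(q_2^*q_2)<\delta^2 .
\end{equation}
\end{theorem}

\begin{remark}\label{free}
Let $r=1$ and $d_0=d$. Regularity then means that $x=(x_1,\dots,x_d)$ has finite free Fisher information. Under this hypothesis a nonconstant self-adjoint $P(x)$ has no atoms \cite{CS,MSW}, and its distribution function is H\"older continuous \cite{BM}. Theorems~\ref{ac} and~\ref{erg} thus show that its distribution is \emph{absolutely continuous}, and that a noncomposite $P(x)$ generates a \emph{maximal abelian subalgebra} of $W^*(x)$. We have not seen either statement in this generality.
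\end{remark}

Identity \eqref{dec} holds in $M_r(\A)$, so it can be evaluated at finite $N$. This is how information passes from the macroscopic to the microscopic scale.

\begin{theorem}\label{micro}
Let $P$ be irreducible. Consider a deterministic sequence of tuples $X$ with $\|X\|\le R$ such that $\tau_N$ converges to a regular $\tau$. Fix $q\in M_r(\A)$ and nonreal $\zeta_1,\zeta_2$, and put $z_n=E+\zeta_n/N$. Then, in measure on $S$,
\begin{gather}
m_N(q;z_1)-m_+(q)-\phi_E(q)\big(m_N(1;z_1)-m_+\big)\to0,\label{mi1}\\
N^{-1}\av{\,|G_N(z_1)(q-\phi_E(q))G_N(z_2)|\,}\to0 .\label{mi2}
\end{gather}
\end{theorem}

We shall use Kolmogorov's weak type inequality in the form
\begin{equation}\label{weak}
\big|\{E:|m_N(q;E+\zeta)|>t\}\big|\le C\av{|q|}/t,\qquad \zeta\notin\R,
\end{equation}
with an absolute constant $C$. It holds because $m_N(q;\cdot)$ is the Stieltjes transform of a measure of total variation at most $\av{|q|}$. The analogous bound holds for $m_\pm(q)$.

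\section{Proofs of Theorem \ref{main} and Corollary \ref{cor}}\label{proofmain}

\subsection{Reduction to a random energy}
It suffices to prove the theorem along a subsequence of any given subsequence. By \eqref{norm} the $\tau_N$ are tight for pointwise convergence on $\A$. By Skorokhod's theorem and the Borel--Cantelli lemma we may assume that all the ensembles live on one probability space, and that almost surely $\tau_N\to\tau$ and $\|X\|\le R$ for large $N$. By Theorem~\ref{loop}(ii), $\tau$ is regular. Hence $\mu_N\to\mu$, and the first assertion of Theorem~\ref{main} follows from Theorem~\ref{ac}.

Let $E,\hat E$ be uniform on $I$, independent of each other and of the matrices. Let $\sigma_N:I\to\{\pm1\}$ be arbitrary deterministic measurable functions. Put
$$s_N(\zeta)=m_N(1;E+\zeta/N)=\int\frac{\Xi_{N,E}(dx)}{x-\zeta},$$
and define $\hat s_N$ in the same way with $\hat E$. By \eqref{weak}, $s_N(i)$ is tight. So $s_N$ is tight in the space of Nevanlinna functions with locally uniform convergence. Along a subsequence,
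\begin{equation}\label{joint}
(\tau,E,\hat E,\sigma_N(E),\hat s_N,s_N)\to(\tau,E,\hat E,\sigma,\hat s,s)\qquad\text{in law}.
\end{equation}
The law of $(\tau,E,\hat E)$ does not depend on $N$. Hence, by Lusin's theorem, \eqref{joint} remains true when we adjoin measurable functions of these variables, such as $\rho(E)$ or $m_\pm$. The representing measure of a Nevanlinna function depends continuously on the function. So $\Xi_{N,E}$ converges jointly with \eqref{joint} to the representing measure $\Xi$ of $s$, which is a configuration. Let $\mathcal F$ be the $\sigma$-field generated by $\tau,E,\hat E,\sigma,\hat s$.

\begin{proposition}\label{cond}
Conditionally on $\mathcal F$, the process $\Xi$ is $\Sine$ with intensity $\rho(E)$, and it is empty if $\rho(E)=0$.
\end{proposition}

Assume this, and put $U_N(E)=F(\Xi_{N,E})-F_\beta(\rho(E))$. Then $\E[U_N(E)U_N(\hat E)]\to0$. This says that $\int_IU_N\,dE\to0$ in mean square, which gives \eqref{main1}. Also $\E[\sigma_N(E)U_N(E)]\to0$. Choosing for $\sigma_N(E)$ the sign of the expectation of $U_N(E)$ at fixed $E$ gives \eqref{main2}.

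\subsection{The limit of the loop equations}
Fix nonreal $\zeta=\zeta_1,\zeta_2,\dots,\zeta_n$ and put $\zeta_{n+i}=\bar\zeta_i$. For $\Psi\in C^1_c(\C^n)$ write $\Psi(s)=\Psi(s(\zeta_1),\dots,s(\zeta_n))$. Let $\Psi_i$, $1\le i\le2n$, be the Wirtinger derivative with respect to $s(\zeta_i)$. Set
$$\mathcal R(s)=\Psi(s)\big[(s(\zeta)-m_+)(s(\zeta)-m_-)+\kappa s'(\zeta)\big]+\frac2\beta\sum_{i=1}^{2n}\Psi_i(s)\,T_s(\zeta,\zeta_i).$$
The integral representation of a Nevanlinna function gives
\begin{equation}\label{nev}
|s'(\zeta)|+|T_s(\zeta,\zeta_i)|\le C|s(\zeta)| ,
\end{equation}
locally uniformly in the nonreal points $\zeta,\zeta_i$.

\begin{lemma}\label{limloop}
On the event $\{E\in S\}$ we have $\E[\mathcal R(s)\mid\mathcal F]=0$.
\end{lemma}

\begin{proof}
Put $z=E+\zeta/N$. Let $\mathcal Q\subset M_r(\A)$ be a finite set which contains $1$ and the $a_kb_l$, and whose span contains all the $K_N$. Let $\vec m_N=(m_N(q;z))_{q\in\mathcal Q}$. Let $\chi_L$ be smooth, compactly supported and equal to $1$ on the ball of radius $L$. Let $\chi$ be Lipschitz, equal to $1$ on $[0,R]$ and to $0$ on $[R+1,\infty)$. With a second test function $\hat\Psi$ of the same kind as $\Psi$, define
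$$\Phi_0=\sigma_N(E)\,\hat\Psi(\hat s_N)\,\Psi(s_N)\,\chi_L(\vec m_N),\qquad
\mathcal Z_N=\chi(\|X\|)\,(\Phi_0\mathcal L_N-\D\Phi_0).$$

For $\|X\|\le R+1$ we have $\|Y_j\|\le CN$. Hence, for $z'=E+\zeta'/N$ with $\zeta'$ fixed,
$$|\D m_N(q;z')|\le C\big(1+N^{-1}\av{|G_N(z')|^2}\big),\qquad N^{-1}\av{|G_N(z')|^2}=\frac{\im s_N(\zeta')}{\im\zeta'},$$
and likewise at $\hat E$. Because of the cutoffs, $\mathcal Z_N$ is therefore bounded uniformly in $N$. The error term of $\mathcal L_N$ contributes $O(N^{-1/2})$ to it.

Let $\Theta(\tau,E,\hat E)$ be a bounded smooth function of $E$, $\hat E$ and finitely many values of $\tau$. Then $\chi(\|X\|)\Theta(\tau_N,E,\hat E)$ is Lipschitz in $X$ for the operator norm, uniformly in $N$, so $\D$ of it is $O(1/N)$. Apply Theorem~\ref{loop}(i), for fixed $E,\hat E$, to the product of this function with $\Phi_0$. As $\tau_N\to\tau$, we obtain
\begin{equation}\label{theta}
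\E[\Theta(\tau,E,\hat E)\,\mathcal Z_N]\to0 .
\end{equation}
Since $\mathcal Z_N$ is bounded, \eqref{theta} extends to all bounded measurable $\Theta$ by approximation in $L^1$.

We now take $\Theta$ vanishing unless $E\in S$ and $|\phi_E(q)|,|m_\pm(q)|\le L_0$ for $q\in\mathcal Q$. Choose $L$ large in terms of $L_0$ and $\Psi$. By \eqref{mi1}, with probability tending to one, $|\vec m_N|<L$ whenever $\Theta\ne0$ and $s_N$ lies in the support of $\Psi$. So $\chi_L$ may be ignored. We evaluate the remaining terms up to errors which tend to zero in probability on $\{\Theta\neq0\}$. Write $\Gamma=\Gamma(\phi_E,\phi_E)$.

We have $K_N\to K$. By \eqref{mi1}, the first two terms of $\mathcal L_N$ may be replaced by the value at $t=s_N(\zeta)$ of
$$\sum_{k\sim l}m^t(a_kb_l)\,m^t(a_lb_k)+m^t(K),\qquad m^t(q)\equiv m_+(q)+\phi_E(q)(t-m_+).$$
This is a quadratic polynomial in $t$ with leading coefficient $\Gamma$. By \eqref{jump}, $m^t(q)=m_\pm(q)$ at $t=m_\pm$. By \eqref{macro} the polynomial vanishes at these two distinct points, so it equals $\Gamma(t-m_+)(t-m_-)$.

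Note that $N^{-1}\av{G_N(z)^2}=s_N'(\zeta)$. By two applications of \eqref{mi2}, the third term of $\mathcal L_N$ may be replaced by
$$\kappa s_N'(\zeta)\sum_{k\sim l}\epsilon_j\,\phi_E(b_l^\dagger b_k)\,\phi_E(a_la_k^\dagger).$$
From $P^\dagger=P$ we get $\phi_E(q^\dagger)=\phi_E(q)$ and
\begin{equation}\label{dag}
\sum_{l\in\Lambda_j}a_l\otimes b_l=\epsilon_j\sum_{l\in\Lambda_j}b_l^\dagger\otimes a_l^\dagger .
\end{equation}
Substituting \eqref{dag} in the sum over $l$, we see that this term is $\Gamma\kappa s_N'(\zeta)$.

Again by \eqref{mi2}, with $z_i=E+\zeta_i/N$,
$$\D s_N(\zeta_i)=-\frac2{\beta N^2}\sum_{k\sim l}\av{G_N(z_i)^2a_kb_l\,G_N(z)\,a_lb_k}=-\frac2\beta\,\Gamma\,T_{s_N}(\zeta,\zeta_i)+o(1).$$
For $\D\hat s_N(\zeta')$ the same formula holds with $\hat z=\hat E+\zeta'/N$ in place of $z_i$, and gives
$$|\D\hat s_N(\zeta')|\le C\big(N^{-1}\av{|G_N(\hat z)|^2}\big)^{1/2}\sum_{k\sim l}\big(N^{-3}\av{|G_N(\hat z)a_kb_lG_N(z)|^2}\big)^{1/2}.$$
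Since $\int|G_N(z)|^2dE=\pi N/|\im\zeta|$, the last bracket has integral $O(1/N)$ in $(E,\hat E)$. So $\D\hat s_N(\zeta')\to0$ in probability.

Altogether $\Theta\mathcal Z_N-\Theta\,\Gamma\,\sigma_N(E)\hat\Psi(\hat s_N)\mathcal R(s_N)\to0$ in probability, and both terms are bounded. By \eqref{joint} and \eqref{theta},
$$\E[\Theta\,\Gamma\,\sigma\,\hat\Psi(\hat s)\,\mathcal R(s)]=0 .$$
The same argument applies with the factor $\sigma$ omitted. As $\Theta$, $L_0$ and $\hat\Psi$ are arbitrary, and $\Gamma>0$ by Theorem~\ref{ac}, the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{cond}}
Fix $\tau$ and a compact set $\Delta\subset\{\rho=0\}\setminus\Crit$. Then $\mu(\Delta)=0$, so
$$\int_\Delta\Xi_{N,E}([-L,L])\,dE\le2L\,\mu_N\{\lambda:\operatorname{dist}(\lambda,\Delta)\le L/N\}\to0 .$$
Hence $\Xi$ is empty on $\{\rho(E)=0\}$.

Now let $\E$ denote a regular conditional expectation given $\mathcal F$, with $E\in S$. Almost surely $\E\mathcal R(s)=0$ for a countable dense family of points $\zeta_i$ and functions $\Psi$. By \eqref{nev} and dominated convergence, this then holds for all of them.

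As in \cite{BMP}, the equations imply moment bounds. Take $n=1$, an integer $k\ge2$, and
$$\Psi(t)=\bar t^{\,2}\,|t|^{2k-4}\,\chi(t/L)^{2k},$$
where now $\chi\in C^1_c(\C)$, $0\le\chi\le1$ and $\chi(0)=1$. Then $|\Psi_i(t)|\le C|t|^{2k-3}\chi(t/L)^{2k-1}$ with $C$ independent of $L$. Put $y=|s(\zeta)|\,\chi(s(\zeta)/L)$, a bounded variable. The identity $\E\mathcal R(s)=0$ and \eqref{nev} give
$$\E y^{2k}\le C\,\E\big[y^{2k-1}+y^{2k-2}\big].$$
So $\E y^{2k}$ is bounded uniformly in $L$, and $s(\zeta)$ has all moments.

By truncation, $\E\mathcal R(s)=0$ now holds for polynomial $\Psi$. Since $m_\pm=\re m_+\pm i\pi\rho(E)$, this is \eqref{BH} for the function
$$\zeta\mapsto\frac{s\big(\zeta/(\pi\rho(E))\big)-\re m_+}{\pi\rho(E)} .$$
Its representing measure is the configuration $\Xi$ dilated by $\pi\rho(E)$. By the theorem of \cite{BH}, this is $\Sine$ with intensity $1/\pi$. Proposition~\ref{cond} and Theorem~\ref{main} are proved. \qed

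\subsection{Proof of Corollary \ref{cor}}
The first statement follows from \eqref{main2} by bounding the indicator of a gap above and below by continuous functions; $\Sine$ almost surely has no point at $0$ or $t$.

For the second, take $0\le\chi\in C_c(\R)$ with integral one. For $\Xi=\sum_i\delta_{t_i}$ with $t_i$ nondecreasing, put $F(\Xi)=\sum_i\chi(t_i)\varphi(t_{i+1}-t_i)$. This function is continuous and $|F|\le C\,\Xi(\chi)$. Also
$$\int_I\Xi_{N,E}(\chi)\,dE\to\mu(I)=\int_I\rho\,dE .$$
Subtract from this the limit \eqref{main1} for the function $\min(\Xi(\chi),L)$. We see that $\int_I(\Xi_{N,E}(\chi)-L)_+\,dE\to0$ in probability as $N\to\infty$ and then $L\to\infty$. Hence \eqref{main1} holds for $F$. Up to boundary terms which are $o(1)$, this is the assertion. \qed

\section{Proofs of Theorems \ref{loop} and \ref{micro}}\label{finite}

\subsection{Proof of Theorem \ref{loop}}
Let $g\in\mathfrak h_j$ be Gaussian with density proportional to $\exp(-\beta N^2\av{g^2}/4)$. Put $\Pi_jZ=(Z+\epsilon_jZ^\dagger)/2$, or $\Pi_jZ=Z$ if $\beta=2$. Then
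$$\E_g[\av{gZ}\,g]=\frac2{\beta N^2}\Pi_jZ,\qquad \E_g[gZg]=\av Z+\frac{\epsilon_j\kappa}NZ^\dagger .$$
For $\beta=1,4$ these follow from the familiar case $\beta=2$ on writing $g=(g_0+\epsilon_jg_0^\dagger)/\sqrt2$, with $g_0$ a GUE matrix of size $N$ or $2N$.

The flow defining $D_j^g$ preserves $dX$. Also $D_j^g\av{V_N}=\av{g\xi_j}$, where $\xi_j=\sum V_N''V_N'$ satisfies $\Pi_j\xi_j=\xi_j$. Let $Y(X)$ be a matrix function with $D_j^gY=\sum Y'gY''$. Integrate $D_j^g(\Phi\av{gY})$ by parts and average over $g$. The result is
\begin{equation}\label{ibp}
\E\Big[\Phi\Big(\av{\xi_jY}-\sum\av{Y'}\av{Y''}-\frac{\epsilon_j\kappa}N\sum\av{Y'^\dagger Y''}\Big)\Big]=\frac2{\beta N^2}\E\big[D_j^{\Pi_jY}\Phi\big].
\end{equation}

For (i) take $Y=Y_j$ and sum over $j$. We have $\Pi_jY_j=Y_j$, by \eqref{dag} and $G^\dagger=G$. The derivative of the resolvent contributes $-\sum_{k,l\in\Lambda_j}b_lGa_k\otimes b_kGa_l$ to $\sum Y'\otimes Y''$. This gives the first and third terms of $\mathcal L_N$. The derivatives of $a_l$ and $b_l$, together with $\av{\xi_jY_j}$, give $m_N(K_N;z)$ and the error term.

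For (ii) take $Y=q\in\A$ and $\Phi=\chi(\|X\|)\Theta(\tau_N)$, with $\chi$ and a smooth $\Theta$ as in the proof of Lemma~\ref{limloop}. In the limit, the difference of the two sides of \eqref{SD} has expectation zero against every $\Theta(\tau)$. So it vanishes almost surely. The $x_j$ are bounded by \eqref{norm}. \qed

\subsection{Proof of Theorem \ref{micro}}
Choose $\varphi,q_1,q_2$ as in \eqref{dec}. Then $\av{|q_2|^2}<\delta^2$ for large $N$. Applying $\phi_E$ to \eqref{dec} gives
\begin{equation}\label{phi2}
\omega(E)\phi_E(q)=\varphi(E)+\phi_E(q_2),\qquad \int_S|\phi_E(q_2)|^2\rho\,dE\le\delta^2 .
\end{equation}
In particular $\phi_E(q_2)\to0$ in measure on $S$ as $\delta\to0$.

Multiply \eqref{dec} by $G_N(z)$ and take the trace. The commutator drops out, and
$$\omega(z)\,m_N(q;z)-\varphi(z)\,m_N(1;z)-m_N(q_2;z)$$
is a polynomial in $z$ whose coefficients are values of $\tau_N$. It converges to the corresponding polynomial for $\tau$. Let $\Delta_N(q)$ denote the left side of \eqref{mi1}. Compare the two identities at $z=z_1$ and at $z=E+i0$, using \eqref{phi2} and \eqref{weak}. We find
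$$\omega(E)\Delta_N(q)-\Delta_N(q_2)\to0\quad\text{in measure on }S.$$
By \eqref{weak} and \eqref{phi2}, $\Delta_N(q_2)$ is small in measure when $\delta$ is small, uniformly for large $N$. Since $\omega$ has finitely many zeros, \eqref{mi1} follows.

For \eqref{mi2} write $G_n=G_N(z_n)$ and $[Z]_E=N^{-1}\av{|G_1ZG_2|}$. If $Z$ does not depend on $E$, the Cauchy--Schwarz inequality and $\int|G_n|^2dE=\pi N/|\im\zeta_n|$ give
\begin{equation}\label{L1}
\int[Z]_E\,dE\le C\av{|Z|^2}^{1/2}.
\end{equation}
Also $\|(H-E)G_n\|\le C$. So for bounded $Z$, possibly depending on $E$,
$$[(H-E)Z]_E+[Z(H-E)]_E\le CN^{-1}\big(\av{|G_1|^2}^{1/2}+\av{|G_2|^2}^{1/2}\big),$$
which tends to zero in $L^2(dE)$. By \eqref{dec} and \eqref{phi2}, the matrix
$$\omega(E)\big(q-\phi_E(q)\big)-\big(q_2-\phi_E(q_2)\big)$$
is a sum of terms of these two kinds. Finally $[q_2-\phi_E(q_2)]_E\le[q_2]_E+|\phi_E(q_2)|\,[1]_E$ is small in measure, by \eqref{L1} and \eqref{phi2}. \qed

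\section{Eigenstates, and proof of Theorem \ref{ac}}\label{secac}

\subsection{Eigenstates}
By an \emph{eigenstate at $E\in\R$} we mean a nonzero positive functional $\psi$ on $M_r(\A)$ such that $\psi(qP)=E\psi(q)$ for all $q$. The form $(b,\tilde b)\mapsto\psi(\tilde b^*b)$ on rows is positive semidefinite. Its null space
$$J_\psi=\{b:\psi(b^*b)=0\}=\{b:\psi(ab)=0\text{ for all columns }a\}$$
is a proper left submodule of $\A^{1\times r}$ which contains the rows of $P-E$. The quotient $\mathcal H_\psi=\A^{1\times r}/J_\psi$ is an inner product space carrying a $*$-representation of $\A$. Write $[b]$ for the class of $b$. By \eqref{dP},
\begin{equation}\label{square}
\Gamma(\psi,\tilde\psi)=\sum_{k\sim l}\psi(a_ka_l^*)\,\tilde\psi(b_l^*b_k)=\sum_j\Big\|\sum_{k\in\Lambda_j}\overline{[a_k^*]}\otimes[b_k]\Big\|^2,
\end{equation}
where the norm is that of $\overline{\mathcal H_\psi}\otimes\mathcal H_{\tilde\psi}$.

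\begin{lemma}\label{sard}
The set $\Crit$ of those $E$ at which there is an eigenstate $\psi$ with $\Gamma(\psi,\psi)=0$ is finite.
\end{lemma}

\begin{proof}
Normalize $\psi(1)=1$. Let $v_1,\dots,v_r\in\mathcal H_\psi$ be the classes of the unit rows. The column $v=(v_i)$ is a unit vector, $bv=[b]$ for every row $b$, and $Pv=Ev$. Let $n$ be the maximal length of a word in $P$. Let $\mathcal H_0$ be the span of the words of length at most $n$ applied to the $v_i$. Its dimension is bounded in terms of $P$.

For $j\le d_0$ let $X_j^0$ be the compression of $x_j$ to $\mathcal H_0$. For $j>d_0$ let $X_j^0$ be a unitary operator on $\mathcal H_0$ which agrees with $x_j$ on $\mathcal H_0\cap x_j^{-1}\mathcal H_0$. Words of length at most $n$ in $X^0$ act on the $v_i$ as before.

Consider the real polynomial $(X,w)\mapsto w^*P(X)w$. Here $X$ runs over tuples of Hermitian and unitary operators on $\mathcal H_0$, and $w$ over the unit sphere of $\mathcal H_0^r$. At $(X^0,v)$ its value is $E$. Its derivative in $w$ vanishes there, because $v$ is an eigenvector. Its derivative $D_j^g$ is $\sum_{k\in\Lambda_j}(a_k^*v)^*g\,(b_kv)$, which vanishes by \eqref{square}. So $E$ is a critical value.

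A polynomial on a smooth semialgebraic manifold has finitely many critical values, since they form a semialgebraic set of measure zero. Only finitely many dimensions of $\mathcal H_0$ occur, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{ac}}
Equation \eqref{SD} remains valid for $q=b\,G(z_1)q_1G(z_2)\cdots G(z_n)\,a$, where $b$ is a row, $a$ is a column, $q_i\in M_r(\A)$ and
$$\partial_jG(z)=-\sum_{k\in\Lambda_j}G(z)a_k\otimes b_kG(z).$$
For large $|z_i|$ this follows from the Neumann series. Both sides are holomorphic in each $z_i$ off the spectrum of $h$, so it holds in general. Taking $q=\sum_{l\in\Lambda_j}b_lG(z)a_l$ and summing over $j$ gives \eqref{macro}.

For $\mu$-almost every $E$, $\phi_E$ is an eigenstate at $E$. By \eqref{square} and the definition of $\Crit$, we have $\Gamma(\phi_E,\phi_E)>0$ unless $E\in\Crit$.

Let $\mu_s$ be the singular part of $\mu$. For $\mu_s$-almost every $E$ we have $|m(1;E+i\eta)|\to\infty$ as $\eta\downarrow0$. Poltoratski's theorem \cite{Po} states that, for $f\in L^1(\mu)$, the ratio of the Stieltjes transforms of $f\mu$ and $\mu$ at $E+i\eta$ tends to $f(E)$ for $\mu_s$-almost every $E$. Divide \eqref{macro} by $m(1;z)^2$ and let $\eta\downarrow0$. We obtain $\Gamma(\phi_E,\phi_E)=0$ for $\mu_s$-almost every $E$. Hence $\mu_s$ is carried by $\Crit$. \qed

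\section{Proof of Theorem \ref{erg}}\label{secerg}

\subsection{Plan of the proof}
Let $\B$ be the commutant of $h$ in $\M$. Let $y\mapsto y^\natural$ be the orthogonal projection of $L^2(\M)$ onto the kernel of the bounded self-adjoint operator $[h,\cdot]$. It is the time average of $e^{ith}ye^{-ith}$, so it maps $\M$ onto $\B$ without increasing norms. Its null space is the closure of the range of $[h,\cdot]$.

Fix a projection $p\in\B$ and put
$$\psi_E(q)=\phi_E(qp),\qquad \tilde\psi_E(q)=\phi_E(q(1-p)).$$
For almost every $E\in S$, each of these is zero or an eigenstate at $E$. We think of them as two families of eigenvectors at the same energy. In Subsection~\ref{norep} we show that they cannot repel, that is, $\Gamma(\psi_E,\tilde\psi_E)=0$. In Subsection~\ref{null} we show that each determines a right factor of $P-E$. In Subsection~\ref{end} we see that for irreducible $P$ these facts force one of the two families to be absent.

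\subsection{Absence of repulsion}\label{norep}
Write $z=E+i\eta$ and $G=G(z)$, so that $G^*=G(\bar z)$.

\begin{lemma}\label{chains}
Let $y\in L^2(\M)$ and $q,\tilde q\in\M$. As $\eta\downarrow0$, in measure on $S$,
$$\eta\,\tau(yGqG^*)\to\pi\rho\,\phi_E(yq^\natural),\qquad
\eta^2\,\tau(yGqG^*\tilde qG)\to\frac{i\pi}2\rho\,\phi_E(yq^\natural\tilde q^\natural).$$
The first limit also holds with $G$ and $G^*$ interchanged.
\end{lemma}

\begin{proof}
Suppose first that $q,\tilde q\in\B$. The two expressions are then integrals of finite measures against $\eta^{-1}k((\lambda-E)/\eta)$, with
$$k(t)=\frac1{1+t^2}\qquad\text{and}\qquad k(t)=\frac1{(t-i)^2(t+i)} .$$
Both kernels are bounded by $(1+t^2)^{-1}$, and their integrals are $\pi$ and $i\pi/2$. So the limits hold almost everywhere, by Lebesgue's differentiation theorem.

It remains to show that the expressions tend to zero when one of the factors $q,\tilde q$ occurring in them is annihilated by $\natural$. Write that factor as $[h-E,q_1]+q_2$, with $q_1,q_2\in\M$ and $\|q_2\|_2\le\delta$. We have $\|(h-E)G\|\le1$ and $\|\eta G\|\le1$. So the commutator cancels one resolvent and contributes
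$$O(\eta\|G\|_2)=O\big((\eta\im m(1;z))^{1/2}\big),$$
which tends to zero almost everywhere. The contribution of $q_2$ is at most $C\eta\|Gy\|_2\|Gq_2\|_2$. As $\int\eta|G|^2dE=\pi$, its integral is at most $C\pi\|y\|_2\,\delta$, with $C$ independent of $\delta$.
\end{proof}

\begin{proposition}\label{zero}
$\Gamma(\psi_E,\tilde\psi_E)=0$ for almost every $E\in S$.
\end{proposition}

\begin{proof}
Let $q,\tilde q\in M_r(\A)$ and $T=GqG^*\tilde qG$. Apply \eqref{SD} to $\sum_{l\in\Lambda_j}b_lTa_l$ and sum over $j$. This gives
$$
\begin{aligned}
&\sum_{k\sim l}\tau(a_kb_l\,GqG^*)\,\tau(a_lb_k\,G^*\tilde qG)\\
&\qquad+2\sum_{k\sim l}m(a_kb_l;z)\,\tau(a_lb_kT)+\tau(KT)=O(1/\eta)
\end{aligned}
$$
for almost every $E$. The first sum comes from the derivative of the middle resolvent, and the second from the two outer ones. The right side collects the derivatives of $q$ and $\tilde q$. Each of its terms is a product of some $m(\,\cdot\,;z)$, which has a finite limit, and a trace with two resolvents, which is $O(\im m(1;z)/\eta)$.

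Multiply by $\eta^2$ and use Lemma~\ref{chains}. With $y=q^\natural$ and $\tilde y=\tilde q^\natural$ we find, almost everywhere on $S$,
$$
\begin{aligned}
&\pi\rho\sum_{k\sim l}\phi_E(a_kb_ly)\,\phi_E(a_lb_k\tilde y)\\
&\qquad+i\sum_{k\sim l}m_+(a_kb_l)\,\phi_E(a_lb_ky\tilde y)+\frac i2\,\phi_E(Ky\tilde y)=0 .
\end{aligned}
$$
By Kaplansky's density theorem we may let $q\to p$ and $\tilde q\to1-p$ in $L^2$, with bounded operator norms. Then $y\to p$, $\tilde y\to1-p$ and $y\tilde y\to0$ in $L^2$. The map $\phi$ is a contraction from $L^1(\M)$ to $L^1(\mu)$. So along a subsequence the second line tends to zero almost everywhere, and the first to $\pi\rho\,\Gamma(\psi_E,\tilde\psi_E)$.
\end{proof}

\subsection{The null module}\label{null}
The next lemma says that a relation satisfied by the eigenvectors can be differentiated. It is an analogue, for continuous spectrum, of the device used in \cite{CS,MSW} to exclude atoms.

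\begin{lemma}\label{invar}
For almost every $E\in S$ with $\psi_E\ne0$, the module $J=J_{\psi_E}$ has the following property. If $b\in J$, $q\in\A$ and $\partial_jb=\sum b'\otimes b''$, then
\begin{equation}\label{inv}
\sum\tau(qb')\,b''-\sum_{k\in\Lambda_j}m_+(a_kqb)\,b_k\ \in\ J .
\end{equation}
The same holds for $\tilde\psi_E$.
\end{lemma}

\begin{proof}
Let $b$ be any row, $a$ any column and $q_1\in M_r(\A)$. Apply \eqref{SD} to $bGq_1G^*a$, multiply by $\eta$, and let $\eta\downarrow0$. The derivative of $q_1$ gives products of two Stieltjes transforms, which disappear in the limit. Use Lemma~\ref{chains} for the other terms, and then let $q_1\to p$ in $L^2$. We get
$$
\begin{aligned}
\phi_E(a\xi_jbp)={}&\sum\tau(b')\,\psi_E(ab'')-\sum_{k\in\Lambda_j}m_+(a_kb)\,\psi_E(ab_k)\\
&+\sum\psi_E(a'b)\,\tau(a'')-\sum_{k\in\Lambda_j}\psi_E(a_kb)\,m_-(ab_k).
\end{aligned}
$$
We also have the Cauchy--Schwarz inequality
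$$|\phi_E(a\xi_jbp)|^2\le\phi_E(a\xi_j\xi_j^*a^*p)\,\psi_E(b^*b).$$
As $\A$ has countable dimension, we may choose the densities to be linear in their arguments. Then both relations hold for all $a,b$ simultaneously, outside one null set of $E$.

If $b\in J$, the left side and the second line of the identity vanish. Since $a$ is arbitrary, this is \eqref{inv} for $q=1$. For general $q$ apply this case to $qb\in J$. The additional terms $\tau(q')q''b$ lie in $J$. Finally, replacing $p$ by $1-p$ gives the statement for $\tilde\psi_E$.
\end{proof}

We need two algebraic facts. The first is that $\A$, being a free product over $\C$ of principal ideal domains, is a free ideal ring. In particular it is a domain, and every submodule of a free left $\A$-module is free; see \cite{Co}, and \cite{Le} for the Schreier technique. The second is an elementary formula of the type familiar from Fox calculus.

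\begin{lemma}\label{fox}
Let $J\subset\A^{1\times r}$ be a left submodule and $\theta:J\to\A$ a module homomorphism. There are a column $w$ and linear maps $\ell_j:\A^{1\times r}\to\A$, vanishing on $J$, such that
\begin{equation}\label{fox1}
\theta(b)=bw+\sum_j\sum b'\,\ell_j(b''),\qquad b\in J,
\end{equation}
where the inner sum runs over the terms of $\partial_jb$.
\end{lemma}

\begin{proof}
Extend $\theta$ to a $\C$-linear map on all rows, and let $w$ be the column of its values on the unit rows. Set
$$
\begin{aligned}
\ell_j(b)&=\theta(x_jb)-x_j\theta(b),&& j\le d_0,\\
\ell_j(b)&=-i\big(\theta(b)-x_j\theta(x_j^{-1}b)\big),&& j>d_0 .
\end{aligned}
$$
These maps vanish on $J$. Let $x$ be $x_j$, or $x_j^{-1}$ with $j>d_0$; in the latter case $\partial_jx=-i\,x_j^{-1}\otimes1$. One checks directly that $\theta(xb)-x\theta(b)=\sum x'\ell_j(x''b)$. Now \eqref{fox1} follows for all rows, by induction on the length of words.
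\end{proof}

Put $f=P-E$. Suppose that $J$ contains the rows of $f$, and let $\theta(f)$ denote the column of their images. Then \eqref{fox1} gives
\begin{equation}\label{fox2}
\theta(f)=fw+\sum_j\sum_{k\in\Lambda_j}a_k\,\ell_j(b_k).
\end{equation}

\begin{proposition}\label{rank}
For almost every $E\in S$ with $\psi_E\ne0$, the module $J=J_{\psi_E}$ has a basis of exactly $r$ elements. If $P$ is irreducible, the rows of $f$ form a basis. The same holds for $\tilde\psi_E$.
\end{proposition}

\begin{proof}
Since $(h-E)G=1+i\eta G$, for almost every $E$ we have
\begin{equation}\label{cancel}
m_+(fy)=\tau(y),\qquad y\in M_r(\A).
\end{equation}

Let $\theta$, $w$, $\ell_j$ be as in Lemma~\ref{fox}, and let $b\in J$. Expand $\ell_j=\sum_q\lambda_q(\cdot)\,q$ in the basis of reduced words $q$. The linear functionals $\lambda_q$ vanish on $J$. Apply $\lambda_q$ to \eqref{inv} and sum over $q$; only finitely many terms are nonzero. As $\tau$ is a trace, this gives
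$$\sum\tau\big(b'\ell_j(b'')\big)=\sum_{k\in\Lambda_j}m_+\big(a_k\ell_j(b_k)\,b\big).$$
Sum over $j$. By \eqref{fox1} and \eqref{fox2}, we get $\tau(\theta(b)-bw)=m_+(\theta(f)b-fwb)$. By \eqref{cancel} the terms containing $w$ cancel, and
\begin{equation}\label{trace}
\tau(\theta(b))=m_+(\theta(f)\,b).
\end{equation}

Now let $(u_i)$ be a basis of the free module $J$, with coordinate homomorphisms $\theta_i$. Only finitely many of the columns $\theta_i(f)$ are nonzero, and
\begin{equation}\label{factor}
f=\sum_i\theta_i(f)\,u_i .
\end{equation}
Take $\theta=\theta_i$ and $b=u_i$ in \eqref{trace}. Since $\theta_i(u_i)$ is the unit of $\A$, we find $m_+(\theta_i(f)u_i)=1$ for every $i$. Hence the basis is finite, and by \eqref{factor} and \eqref{cancel} its cardinality is $m_+(f)=r$.

Thus \eqref{factor} is a factorization $f=f_1f_2$ in $M_r(\A)$, where $f_2$ has the rows $u_i$. The factor $f_2$ is not invertible, because $J$ is proper. If $P$ is irreducible, then for almost every $E$ the factor $f_1$ must be invertible. The rows of $f$ then form a basis of $J$.
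\end{proof}

\subsection{Conclusion}\label{end}
Let $P$ be irreducible. Take $E\in S$ outside the null sets above, and suppose that $\psi_E$ and $\tilde\psi_E$ are both nonzero. By Proposition~\ref{rank}, both have the null module $J=\A^{1\times r}f$, and the rows of $f$ are a basis of it. By Proposition~\ref{zero} and \eqref{square},
$$\sum_{k\in\Lambda_j}\overline{[a_k^*]}\otimes[b_k]=0\qquad\text{for every }j.$$
So if $\lambda$ is a linear functional on rows which vanishes on $J$, the adjoint of $\sum_{k\in\Lambda_j}\lambda(b_k)a_k$ lies in $J$. As $f=f^*$, this column belongs to $f\A^{r\times1}$.

Expanding $\ell_j$ in words as before, we deduce from \eqref{fox2} that $\theta(f)\in f\A^{r\times1}$ for every homomorphism $\theta:J\to\A$. For the coordinate homomorphisms of our basis, the $\theta(f)$ are the unit columns. Hence $f$ has a right inverse and, being self-adjoint, a left inverse. Then $J=\A^{1\times r}$, a contradiction.

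Therefore $\phi_E(p)\in\{0,1\}$ for almost every $E\in S$. By Theorem~\ref{ac} this holds for $\mu$-almost every $E\notin\Crit$. Let $\phi_h(p)$ denote the function $E\mapsto\phi_E(p)$ of $h$. Then
$$\big\|\omega(h)\big(p-\phi_h(p)\big)\big\|_2^2=\int\omega(E)^2\,\phi_E(p)\big(1-\phi_E(p)\big)\,\mu(dE)=0 .$$
The projections span a dense subspace of $\B$, so the first assertion of Theorem~\ref{erg} follows.

In particular $(\omega(h)q)^\natural=\omega(h)q^\natural$ is a function of $h$, and can be approximated in $L^2$ by polynomials $\varphi(h)$. The difference $\omega(h)(q-q^\natural)$ lies in the closure of the range of $[h,\cdot]$, and $M_r(\A)$ is dense in $L^2(\M)$. This gives \eqref{dec}, with $q_2$ defined as the remainder. \qed

\appendix
\section{Verification of the hypotheses in examples}

Bounds such as the following are studied systematically in \cite{GM}. We give a short proof which applies to all three values of $\beta$.

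\begin{proposition}
Let $V_N=\sum_{j\le d_0}W_j(x_j)+W$, where the $W_j$ and $W$ do not depend on $N$. Suppose that each $W_j$ has even degree $2m_j\ge4$ and a positive leading coefficient, and that each word of $W$ contains fewer than $\min_j2m_j$ self-adjoint letters. Then \eqref{norm} holds.
\end{proposition}

\begin{proof}
The weight is integrable by H\"older's inequality for traces. Condition on the group valued matrices. The conditional law is stationary for
$$dX_j=dB_j-\tfrac12\xi_j(X)\,dt,\qquad j\le d_0,$$
where $B_j$ is the Brownian motion in $\mathfrak h_j$ with $B_j(1)$ distributed as the matrix $g$ of Section~\ref{finite}. Put
$$b=1+\max_j\sup_{t\le1}\|B_j(t)\|,\qquad y(t)=\max_{j\le d_0}\|X_j(t)-B_j(t)\| .$$
If $v$ is a unit eigenvector of $X_j-B_j$ with eigenvalue $\pm y$, then
$$\pm v^*\xi_jv\ge cy^{2m_j-1}-Cb\,(y+b)^{2m_j-2}.$$
Hence $\dot y\le-c'y^3$ at almost every time $t\le1$ at which $y\ge C'b$. So there is no explosion, and $y(1)\le C''b$ whatever the initial state. Finally, $b$ is bounded by a constant with probability tending to one, by L\'evy's inequality and the norm bound for the Gaussian ensembles.
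\end{proof}

Thus Theorem~\ref{main} applies, for instance, to $X_1X_2+X_2X_1$ for two matrices in sextic potentials coupled by an arbitrary quartic interaction of any strength. In the group case it applies, for every $V$, to the following polynomial.

\begin{proposition}
If $d_0=0$ and $d\ge2$, then $P=\sum_j(x_j+x_j^{-1})$ is irreducible.
\end{proposition}

\begin{proof}
The domain $\A$ is graded by $\mathbb Z^d$, so Newton polytopes add under multiplication. Let $P-E=f_1f_2$ with $E\ne0$. The polytopes of $f_1$ and $f_2$ are lattice polytopes whose sum is the cross-polytope, and the edges of the latter are primitive.

For $d\ge3$ all its two-dimensional faces are triangles. So its summands are homothetic to it, and one of them is a point. For $d=2$ the only other decomposition is into two primitive segments. In that case $f_1f_2$ would have no component of degree $0$, contrary to $E\ne0$.

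Hence one factor is homogeneous. It then divides the component $x_1$ of $P-E$, and so it is invertible.
\end{proof}

\begin{thebibliography}{DKMVZ}

\bibitem[AW]{AW} M. Aizenman and S. Warzel, \emph{On the ubiquity of the Cauchy distribution in spectral problems}, Probab. Theory Related Fields \textbf{163} (2015).

\bibitem[BM]{BM} M. Banna and T. Mai, \emph{H\"older continuity of cumulative distribution functions for noncommutative polynomials under finite free Fisher information}, J. Funct. Anal. \textbf{279} (2020).

\bibitem[BFG]{BFG} F. Bekerman, A. Figalli and A. Guionnet, \emph{Transport maps for $\beta$-matrix models and universality}, Comm. Math. Phys. \textbf{338} (2015).

\bibitem[BEY]{BEY} P. Bourgade, L. Erd\H{o}s and H.-T. Yau, \emph{Universality of general $\beta$-ensembles}, Duke Math. J. \textbf{163} (2014).

\bibitem[BH]{BH} P. Bourgade and J. Huang, \emph{Loop equations characterize random matrix statistics}, arXiv:2607.07617.

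\bibitem[BMP]{BMP} P. Bourgade, K. Mody and M. Pain, \emph{Optimal local law and central limit theorem for $\beta$-ensembles}, Comm. Math. Phys. \textbf{390} (2022).

\bibitem[CS]{CS} I. Charlesworth and D. Shlyakhtenko, \emph{Free entropy dimension and regularity of non-commutative polynomials}, J. Funct. Anal. \textbf{271} (2016).

\bibitem[CL]{CL} Z. Che and B. Landon, \emph{Local spectral statistics of the addition of random matrices}, Probab. Theory Related Fields \textbf{175} (2019).

\bibitem[Co]{Co} P. M. Cohn, \emph{Free ideal rings and localization in general rings}, Cambridge University Press, 2006.

\bibitem[DG]{DG} P. Deift and D. Gioev, \emph{Universality in Random Matrix Theory for orthogonal and symplectic ensembles}, Int. Math. Res. Pap. (2007); arXiv:math-ph/0411075.

\bibitem[DKMVZ]{DKMVZ} P. Deift, T. Kriecherbauer, K. T.-R. McLaughlin, S. Venakides and X. Zhou, \emph{Uniform asymptotics for polynomials orthogonal with respect to varying exponential weights and applications to universality questions in random matrix theory}, Comm. Pure Appl. Math. \textbf{52} (1999).

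\bibitem[DK]{DK} M. Duits and A. B. J. Kuijlaars, \emph{Universality in the two-matrix model: a Riemann--Hilbert steepest-descent analysis}, Comm. Pure Appl. Math. \textbf{62} (2009).

\bibitem[EKN]{EKN} L. Erd\H{o}s, T. Kr\"uger and Yu. Nemish, \emph{Local laws for polynomials of Wigner matrices}, J. Funct. Anal. \textbf{278} (2020).

\bibitem[FG]{FG} A. Figalli and A. Guionnet, \emph{Universality in several-matrix models via approximate transport maps}, Acta Math. \textbf{217} (2016).

\bibitem[GHW]{GHW} A. Guionnet, J. Huang and X. Wang, \emph{Bulk universality for polynomials of Wigner matrices}, arXiv:2612.10014.

\bibitem[GM]{GM} A. Guionnet and \'E. Maurel-Segala, \emph{Matrix models at low temperature}, arXiv:2210.05239.

\bibitem[Le]{Le} J. Lewin, \emph{Free modules over free algebras and free group algebras: the Schreier technique}, Trans. Amer. Math. Soc. \textbf{145} (1969).

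\bibitem[MSW]{MSW} T. Mai, R. Speicher and M. Weber, \emph{Absence of algebraic relations and of zero divisors under the assumption of full non-microstates free entropy dimension}, Adv. Math. \textbf{304} (2017).

\bibitem[PS]{PS} L. Pastur and M. Shcherbina, \emph{Universality of the local eigenvalue statistics for a class of unitary invariant random matrix ensembles}, J. Stat. Phys. \textbf{86} (1997).

\bibitem[Po]{Po} A. G. Poltoratski, \emph{The boundary behavior of pseudocontinuable functions}, St. Petersburg Math. J. \textbf{5} (1994).

\bibitem[Sh]{Sh} M. Shcherbina, \emph{Orthogonal and symplectic matrix models: universality and other properties}, Comm. Math. Phys. \textbf{307} (2011).

\bibitem[Vo]{Vo} D. Voiculescu, \emph{Limit laws for random matrices and free products}, Invent. Math. \textbf{104} (1991).

\bibitem[Vl]{Vl} J. Vol\v{c}i\v{c}, \emph{Free Bertini's theorem and applications}, Proc. Amer. Math. Soc. \textbf{148} (2020).

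\bibitem[Z]{Z} S. Zelditch, \emph{Quantum ergodicity of $C^*$ dynamical systems}, Comm. Math. Phys. \textbf{177} (1996).

\end{thebibliography}
\end{document}
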